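# Time-periodic spin systems of finite range in two dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

Spin systems are continuous time Markov processes in which every site of a lattice is updated according to the states of nearby sites. Mountford and Ramírez–Varadhan proved that in one dimension every limit law of a finite-range system is stationary, so that lasting oscillations are impossible. We show that this theorem fails in every higher dimension. We construct an attractive, translation-invariant, two-state system of finite range on $\mathbb Z^2$ with a translation-invariant law that is exactly periodic in time. Its density swings from nearly one to nearly zero. In the proof, auxiliary Poisson points make successive signals through the same sites independent, which reduces the dynamics to a recursion of medians.

## 1 Introduction

Many large systems oscillate although their components act at random times. In discrete time this is easy to model, since all components share a clock. In continuous time each component has only its own Poisson clock, and the law of any finite system converges. An infinite system can oscillate forever only if its interactions remove timing errors as fast as they arise.

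The question is whether local interactions between finite-state components can do this. On $\mathbb Z$ they cannot [Mountford, 1995, Ramírez and Varadhan, 1996]. Periodic lattice systems have been constructed using continuous spins [Maes and Shlosman, 2011] or interactions of infinite range [Jahnel and Külske, 2014, Jahnel and Köppl, 2024]. To our knowledge, no example with finitely many states and finite range was known in any dimension. In the plane, physical arguments have pointed against one [Grinstein et al., 1993].

In this work we construct an example on $\mathbb Z^d$ for every $d\ge2$, so the one-dimensional theorem holds in no other dimension. One step of our proof resembles the sampler of [Rao and Teh, 2011] in that both introduce auxiliary Poisson points. They use these to resample a path. We use them to give each of many signals sharing a wire its own independent clocks.

Section 2 reviews spin systems and states the problem. Section 3 builds a network of majority gates and shows that it keeps time, whatever its depth. Section 4 places the network in the plane and derives the periodic law. Section 5 discusses the scope of the result.

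## 2 Spin systems

A configuration is an element $\xi\in\{-1,1\}^{\mathbb Z^d}$. Fix a finite set $V\subset\mathbb Z^d$ and a *rule* $f:\{-1,1\}^V\to\{-1,1\}$. The system with rule $f$ and initial law $\mu$ is generated as follows:

1. Draw $\xi_0\sim\mu$.
2. Independently, give each site $x$ a rate one Poisson process $W_x$, its *clock*.
3. At each ring $t\in W_x$, set $\xi_t(x)=f\big((\xi_{t-}(x+y))_{y\in V}\big)$.

This is a translation-invariant spin system of finite range, written in uniformized form [Jensen, 1953, Harris, 1972]. The clocks do not depend on the state, and a ring that changes nothing is a *virtual jump*. If $f$ is increasing, the system is *attractive*.

We use two standard facts [Liggett, 1985]. First, tracing the updates of a finite set of sites back from time $t$ to time $0$ reaches an almost surely finite set of sites, determined by the clocks. Second, the law $\mu P_t$ of $\xi_t$ is weakly continuous in $\mu$.

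A law is *stationary* if $\mu P_t=\mu$ for all $t$. It is *periodic* if it is not stationary but $\mu P_T=\mu$ for some $T>0$. The theorem of [Mountford, 1995] and [Ramírez and Varadhan, 1996] says that for a system on $\mathbb Z$ with finite range and bounded rates, every weak limit point of $\mu P_t$ as $t\to\infty$ is stationary. This excludes periodic laws. In the plane, [Jahnel and Köppl, 2025] reach the same conclusion for a broad class of systems with a reversible Gibbs measure.

One approach to periodicity starts from a spin model with a broken rotation symmetry and makes its phases rotate [Maes and Shlosman, 2011]. The spins can then be discretized, but the resulting rates have infinite range. This was done in three dimensions by [Jahnel and Külske, 2014], and in one and two dimensions, with long-range interactions, by [Jahnel and Köppl, 2024].

Our construction needs no continuous symmetry. For every $d\ge2$ and $\varepsilon>0$, we find an increasing rule, a time $T>0$ and a translation-invariant law $\mu$ with

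$$\mu P_T=\mu,\qquad \mu\{\xi(0)=1\}\ge1-\varepsilon,\qquad \mu P_{T/2}\{\xi(0)=1\}\le\varepsilon. \tag{1}$$

This is Proposition 8 below.

## 3 Keeping time

We first work on a directed acyclic graph in which each vertex has finitely many vertices upstream. A vertex without inputs is a *source*, and follows a prescribed right-continuous $\pm1$ path on $\mathbb R$. Every other vertex $v$ has an odd number of inputs and an independent rate one Poisson clock $W_v$ on $\mathbb R$. At each ring it adopts the majority of its inputs. If $\rho_v(t)$ is the last ring at or before $t$, its state is

$$S_v(t)=\operatorname{sgn}\sum_{u\to v}S_u(\rho_v(t)). \tag{2}$$

This defines all states at all times. Throughout, $\operatorname{sgn}0=1$.

A *relay* is a vertex with one input, and a *wire* is a chain of relays. A wire of length $L$ delays a switch by $L$, with an error of order $\sqrt L$. To bring this error down to order one by averaging, we need about $L$ independent signals. In the plane only about $L$ wires can arrive from distance $L$, which leaves no margin. We gain one by using each wire at many different times.

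### 3.1 The network

Let $p\ge3$ be an odd integer, to be fixed in Proposition 2, and let $T$ be a large integer. How large $T$ must be will depend on $p$ and $\varepsilon$, but never on the depth $n\ge1$ of the network. Put

$$r=p^3,\qquad m=p^5,\qquad s_j=Tr^j/2,\qquad L_j=Tm^j,\qquad \sigma_j=\sqrt{L_j}.$$

Let $\operatorname{sq}(t)$ be $1$ on $[0,\frac12)+\mathbb Z$ and $-1$ elsewhere. The network $G_n$ is built as follows:

1. For $0\le j\le n$, the *gates* of level $j$ are the $p^{4j}$ pairs $(\mathbf i,\phi)$ with $\mathbf i\in\{1,\dots,p\}^j$ and $\phi\in\{0,\dots,r^j-1\}$. The gates of level $n$ are the sources. The gate of level $0$ is the *root* $o$.
2. Let $(\mathbf i,\phi)$ have level $j<n$. For each $i\in\{1,\dots,p\}$, $k\in\{0,\dots,r-1\}$ and $a\in\{m,\dots,2m-1\}$, run a wire of $aL_j$ relays to it from the gate $(\mathbf ii,\phi+kr^j)$. These relays have level $j+1$.
3. Give the gate $g=(\mathbf i,\phi)$ of level $j$ the *wave* $\psi_g(t)=\operatorname{sq}((t-\phi T)/(2s_j))$. Give the $l$th relay on a wire out of $g$ the wave $\psi_g(t-l)$. Each source follows its wave exactly.

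A *tick* is a pair $(v,\tau)$ such that the wave $\psi_v$ jumps at $\tau$. At a vertex of level $j$, ticks are $s_j$ apart.

We now say which ticks are meant to cause a given one. The *parent* of a relay tick $(v,\tau)$ is $(u,\tau-1)$, where $u$ is the input of $v$. For a gate $g=(\mathbf i,\phi)$ of level $j<n$, divide its inputs into $b=pm$ *groups* of size $r$, one for each pair $(i,a)$. Since $r$ is odd,

$$\sum_{k=0}^{r-1}\operatorname{sq}\Big(\frac{t-k}{r}\Big)=\operatorname{sq}(t).$$

Indeed, the number of positive terms is $(r+1)/2$ if the fractional part of $t$ is below $\frac12$, and $(r-1)/2$ otherwise. As $aL_j$ is a multiple of $2s_j$, every group satisfies

$$\sum_{u\text{ in the group}}\psi_u=\psi_g. \tag{3}$$

The $k$th wave in the group jumps at the times $\phi T+aL_j+s_j(2k+r\mathbb Z)$, and these sets partition the jump times of $\psi_g$. So for each tick $(g,\tau)$, exactly one input $u$ in each group has a tick at $\tau$. These $b$ ticks $(u,\tau)$ are the *parents* of $(g,\tau)$. By (3), a parent has $\psi_u(\tau)=\psi_g(\tau)$, and the other waves in its group sum to zero at $\tau$.

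The ancestry of a tick uses the same wires many times, but it never uses the same tick twice:

**Proposition 1.** *Two different chains of parents starting from the same tick end at different ticks.*

*Proof.* A relay tick has only one parent, so it suffices to consider chains that start and end at gates. A chain from $((\mathbf i,\phi),\tau)$ at level $j$ to level $j'$ is specified by groups $(i_l,a_l)$, $j\le l<j'$. It ends at a gate with word $\mathbf ii_j\cdots i_{j'-1}$, at time $\tau-T\sum_l a_lm^l$. The word determines the $i_l$. The time determines the $a_l$, because the numbers $a_l-m$ are digits in base $m$. □

### 3.2 A recursion of medians

Let $\Gamma_D$ denote a sum of $D$ independent unit exponentials. If different ticks were delayed independently, the lateness $J_j$ of a gate of level $j$ would satisfy $J_n=0$ and

$$X_j=\operatorname*{median}_{(i,a)}\big(J^{i,a}_{j+1}+\Gamma^{i,a}_{aL_j}-aL_j\big),\qquad J_j=X_j+\Gamma_1. \tag{4}$$

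Here superscripts denote copies, and all summands are independent. We take (4) as the definition of the laws of $X_j$ and $J_j$, with $X_n=0$.

**Proposition 2.** *There is an odd $p$ such that, for all large $T$ and all $n$, there are numbers $c_0,\dots,c_n$ with $c_n=0$, $|c_j-c_{j+1}|\le10\sigma_{j+1}$, and*

$$\mathbb P(|X_j-c_j|>x\sigma_j)\le e^{-x},\qquad \mathbb P(|J_j-c_j|>x\sigma_j)\le e^{-x}\qquad(x\ge1). \tag{5}$$

*Moreover, if $0\le D\le2L_j$ and $\Gamma_D$ is independent of $J_j$, then*

$$\mathbb P(|J_j+\Gamma_D-D-c_j|>y\sigma_j)\le18e^{-y/2}\qquad(y\ge0). \tag{6}$$

*Proof.* Take $T\ge16$, so that $\sigma_j\ge4$. We first deduce (6) from (5). For $|\lambda|\le\frac12$ we have $\mathbb Ee^{\lambda(\Gamma_D-D)}\le e^{D\lambda^2}$. Taking $\lambda=\pm1/\sigma_j$ gives $\mathbb P(|\Gamma_D-D|>x\sigma_j)\le2e^{2-x}$. By (5), $\mathbb P(|J_j-c_j|>x\sigma_j)\le e^{1-x}$ for all $x\ge0$. Adding these at $x=y/2$ gives (6).

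We prove (5) by downward induction, the case $j=n$ being trivial. Assume it at level $j+1$ and write $\sigma=\sigma_{j+1}$. Let $Z_1,\dots,Z_b$ be the variables inside the median in (4), each reduced by $c_{j+1}$. Let $Z$ be their median and $F$ the average of their distribution functions. The function $F$ is continuous, and (6) gives $F(-10\sigma)<\frac12<F(10\sigma)$. Choose $c$ with $|c|\le10\sigma$ and $F(c)=\frac12$, and set $c_j=c_{j+1}+c$.

By Stirling's formula, the density of $(\Gamma_D-D)/\sqrt D$ converges locally uniformly to the standard normal density. The wire lengths $D=aL_j$ lie in $[\sigma^2,2\sigma^2]$. So there is an absolute constant $\gamma>0$ such that, for large $T$, each $\Gamma_D-D$ has density at least $2\gamma/\sigma$ on $[-51\sigma,51\sigma]$. Since $\mathbb P(|J_{j+1}-c_{j+1}|\le\sigma)\ge\frac12$, each $Z_k$ has density at least $\gamma/\sigma$ on $[-50\sigma,50\sigma]$.

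For $0<y\le40$ we therefore have $F(c+y\sigma)\ge\frac12+\gamma y$ and $F(c-y\sigma)\le\frac12-\gamma y$. Hoeffding's inequality, applied to the number of $Z_k$ below each of these two points, gives

$$\mathbb P(|Z-c|>y\sigma)\le2e^{-2b\gamma^2y^2}.$$

For $y>40$, the event $|Z-c|>y\sigma$ forces at least $b/2$ of the $|Z_k|$ to exceed $3y\sigma/4$. By (6), its probability is at most

$$2^b\big(18e^{-3y/8}\big)^{b/2}=\big(72e^{-3y/8}\big)^{b/2}\le e^{-by/8}.$$

With the absolute constant $\kappa=\min(2\gamma^2,\frac18)$, both cases give

$$\mathbb P(|Z-c|>y\sigma)\le2\exp\big(-\kappa b\min(y^2,y)\big).$$

Fix an odd $p\ge12/\kappa$. For $x\ge1$, take $y=x/(2\sqrt m)$. Then $y\sigma=x\sigma_j/2$ and $b\min(y^2,y)\ge px/4$, so

$$\mathbb P(|X_j-c_j|>x\sigma_j/2)\le2e^{-3x}\le\tfrac12e^{-x}.$$

Also $\mathbb P(\Gamma_1>x\sigma_j/2)\le e^{-2x}\le\frac12e^{-x}$. Together these prove (5). □

Set $\Delta_j=s_j/(8r)$, so that $\Delta_{j+1}=s_j/8$. Since $r>\sqrt m$, we may take $T$ so large that

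$$|c_j-c_{j+1}|\le s_j/8\quad\text{and}\quad\Delta_j\ge2\qquad\text{for all }j. \tag{7}$$

For a vertex $v$ of level $j$, we write $s_v,c_v,\Delta_v$ for $s_j,c_j,\Delta_j$.

### 3.3 Auxiliary clocks

In the network, successive ticks of a vertex share one clock, and one switch can catch up with another and cancel it. We remove this dependence with auxiliary variables.

Call $\tau+c_v$ the *nominal time* of the tick $(v,\tau)$, and give the tick the *window*

$$I(v,\tau)=[\tau+c_v-s_v/2,\ \tau+c_v+s_v/2).$$

The windows of $v$ partition $\mathbb R$. For each tick of a non-source vertex, draw an independent rate one Poisson process $U_{v,\tau}$ on $\mathbb R$, and define its *private clock*

$$W_{v,\tau}=\big(W_v\cap I(v,\tau)\big)\cup\big(U_{v,\tau}\setminus I(v,\tau)\big).$$

Working down from the sources, we assign to each tick a *trigger time* $\alpha(v,\tau)$ and a *switch time* $\theta(v,\tau)$. At a source both equal $\tau$. Otherwise, $\alpha(v,\tau)$ is the median of the switch times of the parents, and $\theta(v,\tau)$ is the first point of $W_{v,\tau}$ at or after $\alpha(v,\tau)$.

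**Proposition 3.** *For a tick $(g,\tau)$ of a gate of level $j$, the variables $\alpha(g,\tau)-\tau$ and $\theta(g,\tau)-\tau$ have the laws of $X_j$ and $J_j$. For a tick $(v,\tau)$ of the $l$th relay on a wire out of $g$, the variable $\theta(v,\tau)-\tau$ has the law of $J_j+\Gamma_l-l$, with independent summands.*

*Proof.* The windows of a vertex are disjoint, so the private clocks are independent rate one Poisson processes. The trigger time of a tick depends only on the private clocks of its strict ancestors. Hence $\theta-\alpha$ is a unit exponential independent of those clocks. By Proposition 1, the switch times of the parents of a tick depend on disjoint sets of private clocks, and so are independent. Induction from the sources now gives (4) and the claim for relays. □

Call a tick *punctual* if its trigger and switch times are both within $\Delta_v$ of its nominal time. Define the ideal path of $v$ by

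$$\hat S_v(t)=\psi_v(\tau)\operatorname{sgn}(t-\theta(v,\tau)),\qquad t\in I(v,\tau).$$

At a source, $\hat S_v=\psi_v=S_v$. Say that $v$ is *steady at $t$* if all its ticks with nominal time within $3s_v$ of $t$ are punctual. A punctual tick never switches on an auxiliary point, and so the ideal paths obey the true dynamics:

**Proposition 4.** *Suppose that a non-source vertex $v$ and all its inputs are steady at $t$. Then $\rho_v(t)>t-2s_v$ and*

$$\hat S_v(t)=\operatorname{sgn}\sum_{u\to v}\hat S_u(\rho_v(t)).$$

*Proof.* Let $t\in I(v,\tau_0)$. Take $\tau\in\{\tau_0-s_v,\tau_0\}$ and $t'\in I(v,\tau)$. We first show that

$$\operatorname{sgn}\sum_{u\to v}\hat S_u(t')=\psi_v(\tau)\operatorname{sgn}(t'-\alpha(v,\tau)). \tag{8}$$

Let $u$ be an input. Since $|t'-t|<2s_v\le2s_u$, every tick of $u$ with nominal time within $s_u$ of $t'$ is punctual. This has two consequences:

(a) If $t'-c_u$ is more than $\Delta_u$ from every jump of $\psi_u$, then $\hat S_u(t')=\psi_u(t'-c_u)$.

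(b) If $(u,\tau')$ is a tick with $|t'-c_u-\tau'|<s_u-\Delta_u$, then $\hat S_u(t')=\psi_u(\tau')\operatorname{sgn}(t'-\theta(u,\tau'))$.

Statement (a) follows from punctuality of the tick whose window contains $t'$. Statement (b) is the definition if $t'\in I(u,\tau')$, and otherwise follows from (a) and punctuality of $(u,\tau')$.

If $v$ is a relay, apply (b) with $\tau'=\tau-1$. This is allowed because $s_u/2+1<s_u-\Delta_u$, and it gives (8).

If $v$ is a gate of level $j$, then (7) gives $|t'-c_{j+1}-\tau|\le5s_j/8$. Consider one group. By (b), its parent tick $(u,\tau)$ contributes $\psi_v(\tau)\operatorname{sgn}(t'-\theta(u,\tau))$. The waves of the other inputs have no jump in $(\tau-s_j,\tau+s_j)$, so their jumps are at least $3s_j/8>\Delta_{j+1}$ from $t'-c_{j+1}$. By (a), these inputs contribute the values of their waves at $\tau$, which sum to zero. Summing over the $b$ groups gives (8), since $\alpha(v,\tau)$ is the median of the parents' switch times.

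Both ticks $(v,\tau_0-s_v)$ and $(v,\tau_0)$ are punctual. For each of them, $\theta$ is therefore the first point of the true clock $W_v$ at or after $\alpha$. If $t\ge\theta(v,\tau_0)$, then $\rho_v(t)\in[\theta(v,\tau_0),t]$, and the majority in (8) at that time is $\psi_v(\tau_0)$. If $t<\theta(v,\tau_0)$, then

$$\theta(v,\tau_0-s_v)\le\rho_v(t)<\alpha(v,\tau_0).$$

In whichever of the two windows $\rho_v(t)$ lies, the majority in (8) is then $-\psi_v(\tau_0)$. In both cases it equals $\hat S_v(t)$, and $\rho_v(t)>t-2s_v$. □

Some ticks will fail to be punctual, but the root at a given time depends on few enough of them for a union bound.

**Proposition 5.** *Let $\varepsilon>0$. For all large $T$, all $n$, and all $t$ at distance at least $T/8$ from $(T/2)\mathbb Z$,*

$$\mathbb P\big(S_o(c_0+t)\ne\operatorname{sq}(t/T)\big)\le\varepsilon.$$

*Proof.* Put $t_0=c_0+t$. Let $h_o=0$, and let $h_u=\max_{v:\,u\to v}(h_v+2s_v)$ for $u\ne o$. Let $E$ be the event that, for every $u$, all ticks of $u$ with nominal time within $h_u+3s_u$ of $t_0$ are punctual.

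On $E$, we have $S_v=\hat S_v$ on $[t_0-h_v,t_0]$ for every $v$. This follows by induction from the sources, using (2) and Proposition 4. Since $\Delta_0<T/8$, it gives $S_o(t_0)=\operatorname{sq}(t/T)$.

We now count the ticks in $E$. Level $j$ has at most $2mL_jp^{4j}$ vertices. A path from one of them to the root has at most $4L_j$ vertices, so $h_u\le8L_js_j$. Each thus contributes at most $23L_j$ ticks, and level $j$ contributes at most $46mT^2p^{14j}$.

The trigger time of a relay tick is the switch time of its parent, whose nominal time is earlier by $1\le\Delta_j/2$. So by Propositions 2 and 3, a tick of level $j$ fails to be punctual with probability at most $36\exp(-\Delta_j/(4\sigma_j))$. Hence

$$\mathbb P(E^c)\le\sum_{j\ge0}46mT^2p^{14j}\cdot36\exp\Big(-\frac{\sqrt T\,p^{j/2}}{64r}\Big).$$

By $e^{-x}\le30!\,x^{-30}$, this is at most $C_pT^{-13}\sum_jp^{-j}$ with $C_p$ depending only on $p$. It tends to zero as $T\to\infty$, uniformly in $n$. □

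The separate components of this network are not new. Restoring signals with majority gates goes back to [von Neumann, 1956], and iterated medians were studied by [Rousseeuw and Bassett, 1990]. Medians of pulse arrival times are used to distribute clock signals in [Lenzen and Wiederhake, 2020]. Combining phase-shifted waves to multiply a frequency is standard in electronics. What we add is the reuse of wires allowed by Proposition 1. At a distance of order $p^{5j}$, a tick has $p^{6j}$ independent ancestors, carried by only $p^{4j}$ gates. Having more ancestors than the distance controls the timing error. Having fewer gates than the distance lets the network fit in the plane, as we show next.

## 4 Periodic spin systems on the lattice

Fix $\varepsilon>0$. Fix $T$ as in Proposition 5, with also $T\ge4p$ and $e^{-T/8}\le\varepsilon$.

### 4.1 Placing the network in the plane

To obtain a translation-invariant law that still oscillates, we need roots at positive density. We let nearby roots share their higher levels.

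Put $R_j=pm^j$, and call the squares $z+\{0,\dots,R_j-1\}^2$, $z\in R_j\mathbb Z^2$, the *boxes* of level $j$. For $0\le j\le n$, give every box of level $j$ a copy of each gate of level $j$. For $j<n$, connect these gates as in $G_n$, by wires of their own, to the gates of the enclosing box of level $j+1$. All sources follow their waves. Call this network $N_n$. The part of $N_n$ upstream of any root is a copy of $G_n$, so Proposition 5 holds for every root, with the same $c_0$.

**Proposition 6.** *There is a constant $K$, independent of $n$, such that the vertices of $N_n$ can be placed on $\mathbb Z^2$ with at most $K$ at each site, and with every edge joining equal or adjacent sites. Each gate lies in its own box, and the placement is periodic under $R_n\mathbb Z^2$.*

*Proof.* Number the gates of level $j$ by $0\le k<p^{4j}$. In the box with corner $z$, place gate $k$ at $z+p^j(pk+1)(1,1)$. This point lies in the box. Both of its coordinates are divisible by $p^j$ but not by $p^{j+1}$. So each row and each column contains gates of at most one level, and each site contains at most one gate.

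Consider a wire from a gate $g'$, in a box $B$ of level $j+1$, to a gate $g$. Route it along the row of $g'$ to the left side of $B$, then to the right side, then back to the column of $g$, and finally along that column to $g$. This walk visits each site at most four times. Its number of steps $\ell$ satisfies $R_{j+1}/2\le\ell\le4R_{j+1}$.

The wire has $D\in[L_{j+1},2L_{j+1}]$ relays, so $1\le D/\ell\le4T/p$. Place its $l$th relay at step $\lfloor l\ell/D\rfloor$ of the walk. Then edges join equal or adjacent sites, and each step receives at most $4T/p+1$ relays.

It remains to bound the number of walks through a site. If a walk uses the site horizontally, the row determines $j+1$, and the site then determines $B$ and $g'$. There are $m^3$ wires out of $g'$. If a walk uses the site vertically, the column determines $j$, and the site determines $B$. This leaves at most $m$ choices of $g$, each with $prm$ incoming wires. None of these bounds depends on $n$. □

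### 4.2 A single attractive rule

We next store the wiring in spins that never change, so that one rule serves all sites and all $n$.

Give each site $z$ of the placement $K$ *slots* for its vertices, filled periodically. The *type* of $z$ lists the inputs of each slot, as pairs of a displacement and a slot. The list is empty for sources and unused slots. The type also records the displacement and slot of the root in the level $0$ box of $z$. All types belong to a finite set $\Theta$ that does not depend on $n$.

Choose an integer $q\ge2$ with $2q+|\Theta|+K\le\min(\varepsilon,1)\,q^2$, and put $Q=q^2$. Replace $z=(z_1,z_2)$ by the *cell* of sites $(Qz_1+l,z_2)$, with *positions* $l=1,\dots,Q$. The positions have the same roles in every cell:

1. The *markers* $M_+=\{1,\dots,q\}$ hold $1$. The markers $M_-=\{q+1,2q+1,\dots,(q-1)q+1,\ q^2\}$ hold $-1$.
2. There is one *code* position for each element of $\Theta$. The position of the cell's own type holds $1$, and the others hold $-1$.
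3. There are $K$ positions that hold the states of the slots.
4. The remaining positions, a fraction at least $1-\varepsilon$, are *followers*.

An *admissible* configuration is any translate of one of this form, with arbitrary types in $\Theta$ and arbitrary spins at slots and followers. It gives each site a *prescribed value*. For a slot with inputs, this is their majority. For a follower, it is the spin of the recorded root. For any other site, it is the site's own spin.

**Proposition 7.** *There is an increasing rule $f$ that returns the prescribed value at every site of every admissible configuration.*

*Proof.* Let $V=\mathbb Z^2\cap\big([-(p+1)Q,(p+1)Q]\times[-p,p]\big)$. It contains the cell of the origin and every cell to which its type refers. Let $\xi$ and $\xi'$ be admissible with $\xi\le\xi'$ on $V$. We claim that their prescribed values at the origin are in the same order.

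A site with position $l$ in $\xi$ has position $l+\delta$ modulo $Q$ in $\xi'$, for some fixed $0\le\delta<Q$. The differences $l_--l_+$ with $l_\pm\in M_\pm$ cover $\{1,\dots,Q-1\}$. So if $\delta\ne0$, some site in the origin's cell of $\xi$ holds $1$ in $\xi$ and $-1$ in $\xi'$, which is impossible. Thus the cells are aligned. Comparing code positions shows that the origin's cell has the same type in both. The two prescribed values are then the same increasing function of the spins in $V$, which proves the claim.

Now set $f(\zeta)=1$ if some admissible $\xi$ with $\xi|_V\le\zeta$ has prescribed value $1$ at the origin, and $f(\zeta)=-1$ otherwise. This rule is increasing. By the claim, it returns the prescribed value on admissible configurations. □

### 4.3 The periodic law

So far the sources have been driven from outside. Their density tends to zero with $n$, while Proposition 5 is uniform in $n$. We can therefore remove them by taking a limit, which gives the main result.

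**Proposition 8.** *For every $d\ge2$ and $\varepsilon>0$, there are an attractive, translation-invariant spin system of finite range on $\{-1,1\}^{\mathbb Z^d}$, a time $T>0$ and a translation-invariant law $\mu$ satisfying (1).*

*Proof.* Let $d=2$ and take the rule of Proposition 7. It suffices to prove (1) with $3\varepsilon$ in place of $\varepsilon$.

Encode $N_n$ as above, with $-1$ in unused slots. Give every site a clock on $\mathbb R$. Let the vertices evolve by (2), and let each follower copy its root at its own rings. The configuration is always admissible. Almost surely, no ring coincides with another ring or with a jump of a source. So this process obeys the rule $f$ at every site other than the sources.

Consider a follower at time $c_0+T/4+kT/2$, with $k\in\mathbb Z$. Its last ring is independent of the root, and occurred within the preceding $T/8$ with probability at least $1-\varepsilon$. By Proposition 5, its spin is $(-1)^k$ with probability at least $1-2\varepsilon$.

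The law of the process is invariant under a time shift by $Tr^n$ and under spatial shifts in $QR_n\mathbb Z\times R_n\mathbb Z$. Move the origin of space to an independent uniform point of a fundamental domain. Move the origin of time to $c_0+T/4+AT$, where $A$ is independent and uniform on $\{0,\dots,r^n-1\}$. Call the shifted process $\xi^n_t$ and its law at time $t$ $\mu^n_t$. These laws are translation-invariant, and

$$\mu^n_T=\mu^n_0,\qquad\mu^n_0\{\xi(0)=1\}\ge1-3\varepsilon,\qquad\mu^n_{T/2}\{\xi(0)=1\}\le3\varepsilon. \tag{9}$$

The shifted clocks are again independent Poisson processes, and they are independent of the shifts. Their rings after time $0$ are independent of $\xi^n_0$. Use these rings to run the spin system with rule $f$ from $\xi^n_0$, with no driving. Its law at time $t$ is $\mu^n_0P_t$.

On a fixed finite set at a fixed time $t$, the two processes agree unless tracing the updates back to time $0$ reaches a source. The set reached is almost surely finite and is determined by the clocks, with a law that does not depend on $n$. Given the clocks, each site is a source with probability $p^{4n}/(QR_n^2)$, which tends to zero. By bounded convergence, the probability of disagreement tends to zero.

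By compactness, $\mu^n_0$ converges weakly along a subsequence to a translation-invariant law $\mu$. Along this subsequence $\mu^n_0P_t\to\mu P_t$, and hence $\mu^n_t\to\mu P_t$, for every $t\ge0$. Passing to the limit in (9) proves the claim.

For $d>2$, apply the rule within each plane parallel to the first two axes, and start the planes from independent copies of $\mu$. □

The failure of the one-dimensional theorem is not caused by mixing different initial laws:

**Proposition 9.** *For the system of Proposition 8 with $\varepsilon<\frac12$, there is an initial law $\nu$ such that $\nu P_t$ has a non-stationary limit point as $t\to\infty$. One can take $\nu$ to be a point mass, or alternatively to be translation-invariant and ergodic.*

*Proof.* Write $\mu$ as a mixture of point masses, or of its ergodic components. For a component $\nu$, let

$$\beta_k(\nu)=\nu P_{kT}\{\xi(0)=1\}-\nu P_{kT+T/2}\{\xi(0)=1\}.$$

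By (1), the average of $\beta_k$ over components is at least $1-2\varepsilon$ for every $k$. By the reverse Fatou lemma, some component has $\limsup_k\beta_k(\nu)>0$. Along a subsequence attaining this limit, $\nu P_{kT}$ has a weak limit point $\lambda$, and $\lambda P_{T/2}\ne\lambda$. □

## 5 Discussion

We have shown that spin systems of finite range can have periodic laws in every dimension $d\ge2$, even with two states and an attractive, translation-invariant rule. Together with [Mountford, 1995, Ramírez and Varadhan, 1996], this determines exactly the dimensions in which such laws exist. The auxiliary clocks of Section 3.3 make signals that share a wire exactly independent, and this sharing is what allows the construction to fit in the plane.

Our layout resembles the hierarchical tilings of [Robinson, 1971], where each scale has its own rows and columns. It is also close in spirit to the automata of [Gács, 2001], which use an infinite hierarchy to protect information from noise. Here the hierarchy protects a phase from the randomness of the update times.

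Several questions remain. Firstly, our rates are not strictly positive, since the spins that store the wiring never flip. The result therefore does not refute the prediction of [Grinstein et al., 1993] for generic noisy systems in the plane, and we do not settle whether a finite-range system with positive rates can be periodic. Secondly, our range and period are very large, and it would be interesting to find a small rule that oscillates from a simple initial law. Thirdly, our system has many stationary laws. We do not know whether a finite-range system in the plane can have both a periodic law and a unique stationary law.
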